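\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\MM}{\mathbb M}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Supp}{\operatorname{Supp}}
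\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title[The Shafarevich conjecture beyond smooth hypersurfaces]{The Shafarevich conjecture for singular subvarieties of abelian varieties and for varieties with Albanese fibres of dimension at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lawrence and Sawin proved that an abelian variety of dimension at least $4$ over a number field contains, up to translation, finitely many smooth hypersurfaces of a given ample class with good reduction outside $S$. We extend this in two directions. First, we allow subvarieties of any dimension with arbitrary singularities, and we replace good reduction by the condition that certain intersection cohomology groups be unramified. Second, we prove the Shafarevich conjecture for canonically polarized varieties, of any dimension $n$, whose Albanese image has dimension at least $n-1$. The proofs use the Lawrence--Venkatesh method, but need no big monodromy theorem and no condition on Hodge numbers.
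\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $S$ a finite set of primes of $K$, and $A$ an abelian variety over $K$ with a fixed ample line bundle. Write $[m]$ for multiplication by $m$ on $A$. Our first result is the following.

\begin{thm}\label{main1}
Fix a prime $\ell$ and an integer $e$. Up to translation by $A(K)$, there are only finitely many geometrically integral subvarieties $Z\subseteq A$ of degree at most $e$ such that $IH^*([\ell^k]^{-1}Z_{\overline K},\Q_\ell)$ is unramified outside $S$ for every $k\geq0$.
\end{thm}

Say that $Z$ has \emph{birationally good reduction} at $v$ if $Z_{K_v}$ is birational to the generic fibre of a smooth proper $\OO_v$-scheme. That scheme need not embed in a model of $A$, and its generic fibre may depend on $v$.

\begin{cor}\label{maincor}
Up to translation by $A(K)$, there are only finitely many geometrically integral subvarieties of $A$ of bounded degree with birationally good reduction outside $S$. In particular, this holds for hypersurfaces, smooth or singular, in a given N\'eron--Severi class.
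\end{cor}

The main theorem of Lawrence and Sawin \cite{LS} is the case of ample hypersurfaces whose closure in the abelian scheme is smooth. It assumes that $\dim A\geq4$, or that $\dim A=3$ and the degree avoids an explicit infinite set.

Our second result concerns varieties that need not map finitely to any abelian variety. Following \cite{KM2}, a canonically polarized variety has \emph{good reduction outside $S$} if it has a smooth projective model over $\OO_{K,S}$ with relatively ample canonical bundle. The Shafarevich conjecture predicts that there are finitely many such varieties with a given Hilbert polynomial.

\begin{thm}\label{main2}
Fix a polynomial $h$. Up to $K$-isomorphism, there are only finitely many canonically polarized varieties $Y$ over $K$, with Hilbert polynomial $h$ and good reduction outside $S$, whose Albanese image has dimension at least $\dim Y-1$.
\end{thm}

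We do not prove the full conjecture. The next case, Albanese dimension $\dim Y-2$, includes the product of a fixed curve with an arbitrary canonically polarized surface, and so contains the conjecture for all surfaces. Our results are ineffective.

The case of curves is due to Faltings \cite{Fa83}. After \cite{LS}, Kr\"amer and Maculan treated smooth subvarieties with ample normal bundle \cite{KM1}, and then varieties with an unramified map to an abelian variety and ample normal bundle \cite{KM2}. Both papers use the monodromy theorem of \cite{JKLM}, assume that the dimension is less than about half that of the abelian variety, and impose numerical conditions. Lu \cite{Lu} treated certain complete intersections. For surfaces fibred smoothly over a curve, see \cite{Jav}. A cohomological form of the conjecture is known for K3 surfaces \cite{Tak}.

Theorem \ref{main2} rests on a statement about arbitrary smooth families. Call a variety over $\Qb$ \emph{arithmetically dense} if some separated model of finite type, over some ring of $S$-integers, has Zariski dense integral points. For a morphism $s\colon X\to A$, let $\tau_s$ denote translation by $s$ on $A\times X$. A \emph{split} sheaf on $A\times X$ is one of the form $\tau_s(P\boxtimes W)$, with $P$ a simple perverse sheaf on $A$ and $W$ an irreducible local system on $X$.

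\begin{thm}\label{structure}
Let $X$ be smooth, connected and arithmetically dense. Let $f\colon Y\to X$ be smooth and projective, and let $a\colon Y\to A$ be a morphism to an abelian variety, all over $\Qb$. After a finite \'etale base change of $X$, the complex $R(a,f)_*\C$ on $(A\times X)(\C)$ is a direct sum of shifts of split sheaves.
\end{thm}

\subsection{Outline of the proof}
The framework is that of Lawrence and Venkatesh \cite{LV}, who compare global Galois representations with a $p$-adic period map. From \cite{LS} we take the idea of twisting cohomology by torsion characters of $\pi_1(A)$ which Frobenius permutes. From both papers we take the use of weights to constrain subrepresentations.

We do not determine the monodromy groups of these twists. We show instead that, unless the twists are essentially independent of the character, their monodromy has many simple factors of bounded dimension lying in long Frobenius orbits. Each factor imposes a condition on the period map, while a whole orbit contributes a bounded number of parameters. This is enough to contradict Zariski density. If the twists are independent of the character, the structure of cohomology support loci shows that the sheaves in question move by translations.

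To handle singular subvarieties, we show that unramified points are integral on a partial compactification of the base. We can then shrink the base at will.

Theorem \ref{structure} allows different summands to move by different translations. For Theorem \ref{main2} we therefore descend the family to the abelian variety of these translations. The descent is obstructed by the ramification of the Torelli map along the hyperelliptic locus, and we remove the obstruction with the Ceresa cycle.

\subsection{Outline of the paper}
Sections \ref{sec:twist} and \ref{sec:factors} concern complex monodromy. Sections \ref{sec:integral} and \ref{sec:padic} contain the arithmetic argument, which gives Theorems \ref{main1} and \ref{structure} in Section \ref{sec:first}. Section \ref{sec:alb} treats families with Albanese fibres of dimension at most one, and Section \ref{sec:final} completes the proof of Theorem \ref{main2}.

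\section{Twisted cohomology in families}\label{sec:twist}

In this section and the next we work over $\C$. Put $\Lambda=\pi_1(A)$. Let $T=T(A)=\operatorname{Spec}\Q[\Lambda]$ be the torus of characters, and let $L_\chi$ be the local system attached to $\chi\in T(\C)$. We use the following facts from \cite{KW} and \cite[Theorems 2.2, 4.1, 5.1]{Sch}.
\begin{enumerate}
\item[(A)] If $P$ is perverse, then $H^j(A,P\otimes L_\chi)=0$ for $j\neq0$ and general $\chi$.
\item[(B)] For a constructible complex $P$, each locus $\{\chi: H^j(A,P\otimes L_\chi)\neq0\}$ is a finite union of translates of subtori $T(A/B)$, with $B$ an abelian subvariety. If all these loci are empty, then $P=0$.
\item[(C)] A simple perverse sheaf has the form $L_\psi\otimes q^*Q[\dim B]$, where $q\colon A\to A/B$ and $Q$ is simple of positive Euler characteristic. For sheaves of geometric origin, $\psi$ can be taken torsion.
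\end{enumerate}

\subsection{The generic representation}
Let $X$ be a smooth connected variety and $\Gamma=\pi_1(X)$.

\begin{dff}
A \emph{datum} over $X$ consists of smooth projective morphisms $f\colon Y\to X$ and $g\colon D\to X$, an $X$-morphism $D\to Y$, a morphism $a\colon Y\to A$, and an integer $i\geq 0$. Fibres may be disconnected, and $D$ may be empty. For a local system $L$ on $A$, put
\[ V(L)=\ker(R^if_*a^*L\to R^ig_*a^*L). \]
\end{dff}

Write $V_\chi=V(L_\chi)$, and fix $N$ with $\dim V_\chi\leq N$ for all $\chi$. Put $\VV_m=V([m]_*\Q)$. This is the kernel of restriction between the cohomology of the pullbacks of $Y$ and $D$ along $[m]$. It is a polarizable variation of Hodge structure, with a lattice and an action of $A[m]$, and $\VV_m\otimes\C=\bigoplus_{\chi\in T[m]}V_\chi$.

Taking for $L$ the tautological local system of $\Z[\Lambda]$-modules gives a finitely generated $\Z[\Lambda]$-module with an action of $\Gamma$. Over a dense open $T^\circ\subseteq T$ it is locally free with fibres $V_\chi$. Let $V_\eta$ be its fibre over $F=\overline{\Q(T)}$. As $\Z[\Lambda]$ is normal, the characteristic polynomials of elements of $\Gamma$ on $V_\eta$ and on $\End V_\eta$ have coefficients in $\Z[\Lambda]$.

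\begin{dff}
The representation $V_\eta$ is \emph{projectively constant} if, for some $\Gamma^\circ\subseteq\Gamma$ of finite index, every irreducible $\Gamma^\circ$-subquotient has the form $M\otimes\psi$, with $M$ defined over $\Qb$ and $\psi\colon\Gamma^\circ\to F^\times$ a character.
\end{dff}

\begin{lem}\label{nonconstant}
If $V_\eta$ is not projectively constant, there are $\Gamma^\circ\subseteq\Gamma$ of finite index and a $\Gamma^\circ$-subquotient $\fh$ of $\End V_\eta$ with the following properties. The space $\fh$ is a simple Lie algebra, $\Gamma^\circ$ acts on it through a Zariski dense subgroup of $\Aut(\fh)^\circ$, and some $\gamma\in\Gamma^\circ$ has an eigenvalue $\lambda\notin\Qb$ on $\fh$.
\end{lem}

\begin{proof}
Choose $\Gamma^\circ$ with connected Zariski closure in $GL(V_\eta)$. Let $W$ be an irreducible subquotient, of rank $r$.

Suppose that, for each element of $\Gamma^\circ$, all ratios of eigenvalues on $W$ lie in $\Qb$. The abelianization of $\Gamma^\circ$ is finitely generated, so there is a character $\psi$ such that $\psi^{-r}\det W$ is $\Qb$-valued. Then $W\otimes\psi^{-1}$ has traces in $\Qb$, and so is defined over $\Qb$.

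Hence, for some $W$ and $\gamma$, some ratio is transcendental. The Zariski closure of $\Gamma^\circ$ in $GL(W)$ is connected reductive, and any two weights of $W$ differ by a sum of roots. So $\gamma$ has a transcendental eigenvalue on a simple ideal $\fh$ of its Lie algebra.
\end{proof}

\subsection{Sheaves that move by translation}
By the decomposition theorem \cite{BBD}, $R(a,f)_*\C$ is a direct sum of shifts of sheaves $\cP$ such that $\cP[\dim X]$ is a simple perverse sheaf. We call these its \emph{constituents}. For general $x$ the fibre $\cP_x$ is perverse.

The groups $H^j(A,\cP_x\otimes L_\chi)$ form local systems on all of $X$, since they are summands of the cohomology of $Y_x$ with coefficients in $a^*L_\chi$. By (B), the support of $\cP$ therefore dominates $X$. Write $V_\chi(\cP)$ for the local system with $j=0$, and $V_\eta(\cP)$ for its generic version, over $\overline{\C(T)}$.

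\begin{prop}\label{rigid}
Suppose that $V_\eta(\cP)$, restricted to a subgroup of finite index, contains an irreducible representation $M\otimes\psi$, with $M$ defined over $\C$ and $\psi$ a character. Then $\cP$ becomes a direct sum of split sheaves on a finite \'etale cover of $X$.
\end{prop}

\begin{proof}
It is enough to find one split summand on some finite \'etale cover. Indeed, $\cP$ is then a summand of the pushforward of that sheaf, and we can pass to the Galois closure. So we may pass to covers freely.

Spreading out, we get an irreducible variety $T'$, a dominant map $t\mapsto\chi(t)$ to $T$, and inclusions $M\otimes\psi_t\subseteq V_{\chi(t)}(\cP)$. Twisting $M$, we may assume that $\psi_{t_0}=1$ for some $t_0$.

Let $\overline X$ be a normal crossings compactification and $A'=\operatorname{Alb}(\overline X)$. Along a boundary divisor, the nearby cycles of $\cP\otimes L_\chi$ are those of $\cP$ tensored with $L_\chi$. So the eigenvalues of a boundary loop on $V_\chi(\cP)$ lie in a finite set independent of $\chi$. As $T'$ is connected, $\psi_t$ kills the boundary loops, and also the torsion in $H_1(\overline X,\Z)$. Thus $\psi_t\in T(A')$.

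Apply (B) to the pushforward of $\cP\otimes M^\vee$ to $A\times A'$. The locus
\[ \{(\chi,\psi): H^0(A\times X,\cP\otimes M^\vee\otimes(L_\chi\boxtimes L_\psi))\neq0\} \]
is a finite union of translates of subtori $T((A\times A')/B)$. For general $\chi$, (A) identifies this cohomology group with $\operatorname{Hom}_\Gamma(M\otimes\psi^{-1},V_\chi(\cP))$. It is therefore nonzero for at least one $\psi$, and for only finitely many. So some component of the locus is finite and surjective over $T$. For the corresponding $B$, the map $A\to(A\times A')/B$ is an isogeny, and hence so is $B\to A'$.

Replace $X$ by $X\times_{A'}B$, and let $s$ be the composite $X\to B\to A$. If $(\chi,\psi)$ is trivial on $B$, then $L_\chi\boxtimes L_\psi$ is now the pullback of $L_\chi$ by $(z,x)\mapsto z-s(x)$. Put $\cP'=\tau_{-s}\cP$. We obtain a twist $M'$ of $M$ by a character such that
\[ H^0(A\times X,\cP'\otimes M'^\vee\otimes L_\chi)\neq0\quad\text{for all }\chi. \]

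We conclude as in \cite[Lemma 4.4]{LS}. Let $\pi$ be the projection to $A$. By (A), the perverse sheaf $P={}^p\mathcal H^0R\pi_*(\cP'\otimes M'^\vee)$ is nonzero. The perverse cohomology in negative degrees vanishes \cite[4.2.4]{BBD}. Adjunction therefore gives a nonzero map $P\boxtimes M'\to\cP'$. Since $\cP'$ is semisimple, it has a split summand.
\end{proof}

\section{Many simple factors}\label{sec:factors}

Let $\fg$ be the Lie algebra of the algebraic monodromy group of $\VV_m\otimes\C$. It is semisimple \cite{De71}, and we call its simple ideals \emph{factors}. The Hodge cocharacter normalizes $\fg$ \cite{An}. So each factor $\fs$ carries a Hodge filtration, defined by a cocharacter of its adjoint group, with jumps in $[-i,i]$. Call $\fs$ \emph{active} if this filtration is nontrivial. A factor that is not active has unitary monodromy.

Let $\Supp\fs$ be the set of $\chi\in T[m]$ such that $\fs$ acts nontrivially on $V_\chi$. Then $\dim\fs\leq N^2$, and each $\chi$ lies in the support of at most $N$ factors.

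\begin{prop}\label{many}
Suppose $V_\eta$ is not projectively constant. There are $\delta_0>0$ and $u_0$ with the following property. Fix integers $u\geq u_0$ and $c\geq1$, and let $m$ be sufficiently large. Then for at least $\delta_0\#T[m]$ characters $\chi\in T[m]$ there is an active factor $\fs$ with
\[ \chi\in\Supp\fs,\qquad \chi^{u^j}\notin\Supp\fs\quad(1\leq j<c). \]
\end{prop}

\begin{proof}
Take $\Gamma^\circ,\fh,\gamma,\lambda$ from Lemma \ref{nonconstant}. Spread them out over an integral $\Q$-scheme $T'$ \'etale over $T^\circ$. For $t\in T'(\C)$ above $\chi$, we get a simple Lie algebra $\fh_t$ which is a subquotient of $\End V_\chi$.

After shrinking $T'$, the group $\Gamma^\circ$ acts irreducibly on every $\fh_t$ with infinite image. Indeed, irreducibility is an open condition, and by Jordan's theorem finite subgroups of $GL(\fh_t)$ satisfy a fixed law $[x^J,y^J]=1$, which fails generically. The Lie algebra of the Zariski closure of $\Gamma^\circ$ is then a nonzero invariant subspace of $\fh_t$, so $\Gamma^\circ$ is dense in $\Aut(\fh_t)^\circ$.

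If $\chi\in T[m]$, it follows that there is a factor $\fs_t$ with $\chi\in\Supp\fs_t$ and a $\Gamma^\circ$-equivariant isomorphism $\fs_t\cong\fh_t$.

\emph{Activity.} Choose $t$ above a torsion point. The traces of $\Gamma^\circ$ on $\fh_t$ are integers of a fixed number field. By Burnside's theorem there are infinitely many of them. So, after replacing $t$ by a Galois conjugate, some trace has absolute value greater than $\dim\fh$. This inequality holds on a neighbourhood of $t$, whose image contains a nonempty open subset of the compact torus $\operatorname{Hom}(\Lambda,S^1)$. For large $m$, this subset contains a proportion at least $2\delta_0$ of $T[m]$, for some fixed $\delta_0>0$. The corresponding factors are not unitary, and so are active.

\emph{Supports.} Let $Q(\chi,y)$ be the characteristic polynomial of $\gamma$ on $\End V_\eta$, and let $Q_0(\chi,y)$ be the minimal polynomial of $\lambda$ over $\Q(T)$. Both lie in $\Z[\Lambda][y]$, and some coefficient of $Q_0$ is nonconstant.

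Choose a monomial valuation of $\Q(T)$ which is negative on that coefficient. Then $Q_0$ has a root of negative valuation. By Newton polygons, the valuations of the roots of $Q(\chi^w,y)$ are $w$ times those of $Q(\chi,y)$. So there is a $u_0$ such that, for all $w\geq u_0$, the irreducible polynomial $Q_0$ does not divide $Q(\chi^w,y)$. Their resultant is then a nonzero function on $T$.

Suppose $\chi^w\in T^\circ\cap\Supp\fs_t$. Then $\fs_t$ embeds equivariantly in $\End V_{\chi^w}$, so $\lambda(t)$ is a common root and the resultant vanishes at $\chi$. Taking $w=u,\dots,u^{c-1}$, we need only discard the $\chi$ in a proper closed subset of $T$ independent of $m$. Their proportion in $T[m]$ tends to zero.
\end{proof}

\section{Unramified points are integral}\label{sec:integral}

Now let the datum be defined over $K\subset\C$, with $X$ geometrically connected. Fix $m$, put $V=\VV_m$, and write $V_p$ for its $p$-adic \'etale realization.

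\begin{lem}\label{integral}
Suppose $V_{\ell,x}$ is unramified outside $S$ for a Zariski dense set of $x\in X(K)$. Then there are a geometrically connected finite \'etale cover $X_1\to X$ over $K$, a finite set $S'\supseteq S$, and a smooth $\OO_{K,S'}$-scheme $\cX'$ containing a model $\cX_1$ of $X_1$ as a fibrewise dense open subscheme, such that:
\begin{enumerate}
\item the algebraic monodromy group of $V$ on $X_{1,\C}$ is connected;
\item the datum extends to smooth projective families over $\cX_1$, and each $V_p$ extends to a lisse sheaf on $\cX'[1/p]$;
\item the set $\Sigma=X_1(K)\cap\cX'(\OO_{K,S'})$ is Zariski dense.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the natural lattice in $V_\ell$. Choose $b\geq2$ so large that the monodromy transformations which are trivial modulo $\ell^b$ have connected Zariski closure. By Hermite's theorem, there are finitely many possibilities for the Galois module $H_x/\ell^b$. So one of them, say $H_0$, occurs for a Zariski dense set of our points.

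These points lift to $K$-points of the finite \'etale cover $\operatorname{Isom}(H_0,H/\ell^b)$. Let $X_1$ be a component in which the lifts are dense. It is geometrically connected, (1) holds, and the local monodromy at infinity is unipotent.

Choose a strict normal crossings compactification of $X_1$. Remove the boundary components with nontrivial local monodromy, and call the result $X'$. Spread everything out over some $\OO_{K,S'}$, with $\ell$ invertible, so that the boundary is a relative normal crossings divisor. Each $V_p$ is lisse on $\cX_1[1/p]$ and extends to $X'$. Purity of the branch locus gives (2).

Suppose one of our points reduces, at $v\notin S'$, to a point lying on the boundary components $D_1,\dots,D_r$, with intersection multiplicities $a_j>0$. Let $N_j$ be the logarithms of the local monodromies. By Abhyankar's lemma, tame inertia at $v$ acts on $V_{\ell,x}$ through $\exp(\sum a_jN_j)$. Hence $\sum a_jN_j=0$.

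By Cattani and Kaplan \cite{CK}, the weight filtration of $\sum a_jN_j$ is the same for all positive real $a_j$. So all these sums vanish, and every $N_j$ is zero. The point therefore reduces into $\cX'$, which proves (3).
\end{proof}

\section{The $p$-adic argument}\label{sec:padic}

\begin{thm}\label{LVthm}
Suppose that for every power $m$ of $\ell$ there is a finite set $S_m$ such that the $\ell$-adic realization of $\VV_m$ is unramified outside $S_m$ at a Zariski dense set of points of $X(K)$. Then $V_\eta$ is projectively constant.
\end{thm}

The proof occupies this section. Suppose the conclusion fails.

\subsection{Choice of parameters}
Take $\delta_0,u_0$ from Proposition \ref{many}, and put
\[ \delta=\delta_0/N,\qquad e=\dim X+N^4. \]
Choose $c$ so that
\begin{equation}\label{c}
\delta c\geq e\,[K:\Q]\,(iN^2+1).
\end{equation}

Let $K'$ be the Galois closure of $K$. Apply Bogomolov's theorem \cite{Bo} to the product of the conjugates of $A$. It shows that $\Gal_{K'}$ contains an element acting on the $\ell$-adic Tate module of this product as a scalar $u=1+\ell^a$, with $a\geq 1$ and $u\geq u_0$.

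Choose a power $m$ of $\ell$ for which Proposition \ref{many} holds, and apply Lemma \ref{integral}. By Chebotarev's theorem there is a prime $p$, not below $S'$ and split completely in $K$, such that Frobenius at every $v\mid p$ acts on $A[m]$ as $u$. We may take $A[m]$ to be \'etale at these primes. Fix an isomorphism $\Qb_p\cong\C$. It determines a place $v_0\mid p$ of $K\subset\C$.

\subsection{Period maps}
Let $v\mid p$, so that $K_v=\Q_p$. The local system $V_p$ is crystalline over the completion of $\cX_1$ at $v$, by the crystalline comparison theorem \cite{Fa89,TT}. Crystallinity on a smooth formal scheme can be tested at the generic point of the special fibre \cite[Theorem 1.1]{Moon}. Hence $V_p$ is crystalline over the completion of $\cX'$.

On each residue disk $\Omega\subseteq\cX'(\OO_v)$ we thus have a $\phi$-module $\mathsf D$ and an analytic family of filtrations $F_x$, with
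\[ D_{\rm cris}(V_{p,x})=(\mathsf D,\phi,F_x). \]
On $\Omega\cap X_1$, the underlying filtered connection is the Gauss--Manin connection, by the de Rham comparison theorem \cite{Scholze}. From now on we extend coefficients to $\Qb_p$. The operator $\phi$ is linear.

The monodromy group on $X_1$ is connected and semisimple. So $\fg$ is the annihilator of the monodromy invariants in the tensor powers of $V$. By the theorem of the fixed part \cite{De71}, these invariants come from the cohomology of smooth compactifications of fibre powers of the family. They therefore correspond under the comparison isomorphisms.

Consequently $D_{\rm cris}$ carries the \'etale realization of $\fg$ to its de Rham realization in $\End\mathsf D$. After tensoring with $B_{\rm dR}$ we get a bijection between their factors. It preserves supports, because the comparison is compatible with the action of $A[m]$. By the choice of $p$, the operator $\phi$ permutes the eigenspaces of $A[m]$ on $\mathsf D$ by $\chi\mapsto\chi^{u}$ or its inverse. It permutes the supports of the de Rham factors in the same way.

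The filtrations $F_x$ lie in the flag variety $\mathcal H=\prod_{\fs}\mathcal H_{\fs}$, where $\mathcal H_\fs$ is the conjugacy class of the Hodge filtration on the de Rham factor $\fs$. We have $\dim\mathcal H_\fs>0$ exactly when $\fs$ is active at $v$.

\begin{lem}\label{AS}
If $\mathcal Z\subseteq\mathcal H$ is constructible of codimension at least $\dim X$, then $\{x\in\Omega\cap X_1:F_x\in\mathcal Z\}$ is not Zariski dense in $X_1$.
\end{lem}

\begin{proof}
This is the argument of \cite[Lemma 9.3]{LV} and \cite[Theorem 6.4]{LS}. We check that the boundary does not interfere. We may take $\mathcal Z$ closed. The disk $\Omega$ lies in an affinoid on which $F$ is analytic, so the preimage of $\mathcal Z$ has finitely many irreducible components.

Suppose a component contains a point $y\in\Omega\cap X_1$. The $p$-adic and complex period maps have the same formal germ at $y$. By the Ax--Schanuel theorem \cite{BT}, in the form \cite[Lemma 6.3]{LS}, a nonzero regular function vanishes on the complex germ of the preimage of $\mathcal Z$. A power of this function vanishes on the formal germ, and hence on the component.
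\end{proof}

\subsection{A Galois orbit of factors}
The group $\Gal_K$ permutes the \'etale factors, independently of $x\in\Sigma$, and compatibly with its action on their supports. Call $\fs$ \emph{moving} if $\Supp\fs$ is not stable under $\chi\mapsto\chi^{u^j}$ for any $1\leq j<c$. This property and the number $\#\Supp\fs$ are constant on Galois orbits.

The sum of $\#\Supp\fs$ over all factors is at most $N\#T[m]$. By Proposition \ref{many}, the sum over the moving factors which are active at $v_0$ is at least $\delta_0\#T[m]$. So there is a Galois orbit of moving factors, of size $r$ say, in which at least $\delta r$ factors are active at $v_0$. Let $\fa$ be the sum of this orbit.

At every $v\mid p$, the $r$ factors of $D_{\rm cris}(\fa)$ fall into $\phi$-orbits of length at least $c$. In particular, there are at most $r/c$ such orbits.

We divide $\Sigma$ into two parts, according to whether the Galois representation $\fa_x$ is semisimple. We show that neither part is dense.

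\subsection{Semisimple points}
For a prime $w\notin S'$ not above $p$, the trace of Frobenius at $w$ on $V_{p,x}$ depends only on the reduction of $x$ in the finite set $\cX'(\mathbb F_w)$. By Faltings's lemma \cite{Fa83}, the semisimplification of $V_{p,x}$ is determined by finitely many such traces. So it takes finitely many values.

Fix a factor $\fs\subseteq\fa$, with stabilizer $\Gal_{K_1}$. Then $\fa_x$ is induced from $\fs_x\subseteq\End V_{p,x}$. If $\fa_x$ is semisimple, then so is $\fs_x$, and $\fs_x$ lies in one of finitely many isomorphism classes.

Fix one such class, a residue disk at $v_0$, and a point $x_0$ belonging to both. For any other such point $x$, there is a linear Galois-equivariant isomorphism $\fa_{x_0}\to\fa_x$ taking factors to factors. It gives a linear automorphism $g$ of $D_{\rm cris}(\fa)$ which commutes with $\phi$, permutes the factors, and satisfies $F_x=gF_{x_0}$.

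Some $\phi$-orbit $O$ contains at least $\delta c\geq e$ active factors. Since $g$ commutes with $\phi$, its restriction to $g^{-1}O$ is determined by its restriction to a single factor. So the projection of $F_x$ to $\prod_{\fs\in O}\mathcal H_\fs$ lies in a fixed constructible set of dimension at most $N^4$. The product has dimension at least $e=\dim X+N^4$. Lemma \ref{AS} shows that these points are not dense.

\subsection{The other points}
Suppose $\fa_x$ is not semisimple. The Zariski closure of the Galois image in $\Aut(\fa_x)$ then has a nontrivial unipotent radical, whose Lie algebra lies in $\fa_x$. Let $\fn$ be the direct sum of the projections of this Lie algebra to the factors.

The space $\fn$ is Galois-stable. Its intersection with each factor is a subalgebra of nilpotent elements, which is nonzero by transitivity. So, at each $v$, we have
\[ D_{\rm cris}(\fn)=\bigoplus_\fs\fn_{v,\fs}, \]
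where the nonzero subspaces $\fn_{v,\fs}\subseteq\fs$ are permuted by $\phi$, and each lies in the nilradical of a Borel subalgebra.

For a filtration $F$ and a subspace $\fn'$, put $t_F(\fn')=\sum_j j\dim\Gr_F^j\fn'$. The character $\det\fn$ is crystalline above $p$ and pure of weight zero. Its composite with the transfer from $\Gal_\Q$ is a power of the cyclotomic character times a character of finite order, and by purity the power is zero. Thus, as in \cite[Lemma 8.1]{LS},
\begin{equation}\label{balance}
\sum_{v\mid p}\sum_\fs t_{F_x}(\fn_{v,\fs})=0 .
\end{equation}

Let $\fs$ be active, and let $\fn'\neq0$ lie in the nilradical of a Borel subalgebra $\mathfrak b\subset\fs$. We claim that the closed set
\[ \mathcal Z(\fn')=\{F\in\mathcal H_\fs:t_F(\fn')\geq0\} \]
is a proper subset. For general $F$, the parabolic $F^0$ contains a Borel subalgebra opposite to $\mathfrak b$, so $F^1\cap\fn'=0$. Also $\fn'\not\subseteq F^0$ for general $F$, since the intersection of all conjugates of $F^0$ is a proper ideal of $\fs$, hence zero. These two conditions give $t_F(\fn')\leq-1$.

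Call a pair $(v,\fs)$ \emph{special} if $\fs$ is active at $v$ and $F_x\in\mathcal Z(\fn_{v,\fs})$. In \eqref{balance}, an inactive pair contributes $0$, a special pair at most $iN^2$, and every other pair at most $-1$. There are at least $\delta r$ active pairs. So at least $\delta r/(iN^2+1)$ pairs are special. By \eqref{c}, for some $v$ there is a single $\phi$-orbit containing $e$ special factors.

Fix $v$, the residue disk, and these $e$ factors. There are finitely many choices. The $e$ subspaces $\fn_{v,\fs}$ are obtained from one of them by applying fixed powers of $\phi$, and that one varies in a Grassmannian of dimension at most $N^4$. For each value of it, $F_x$ satisfies a proper closed condition in each of $e$ different spaces $\mathcal H_\fs$. So $F_x$ lies in a fixed constructible set of codimension at least $e-N^4=\dim X$.

By Lemma \ref{AS}, these points are not dense either. This contradicts Lemma \ref{integral}(3), and proves Theorem \ref{LVthm}. \qed

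\section{Singular subvarieties and the structure theorem}\label{sec:first}

\begin{proof}[Proof of Theorem \ref{main1}]
The subvarieties in question are $K$-points of a Hilbert scheme of finite type. Suppose two of them are translates over $\overline K$. They then differ by a $K$-point of the quotient of $A$ by their common stabilizer. By the Mordell--Weil theorem and Poincar\'e reducibility, $A(K)$ has finite cokernel in the $K$-points of this quotient. So it suffices to prove finiteness up to translation over $\C$.

By Noetherian induction, we may work with a family $Z\subseteq A\times X$ in which our points are dense, with $X$ smooth and geometrically connected. We must show that, after shrinking $X$, all fibres are translates of each other.

Let $B$ be the identity component of the stabilizer of the geometric generic fibre. It is defined over $K$. Put $\overline A=A/B$ and $\overline Z=Z/B$, and let $d$ be the dimension of the fibres of $\overline Z$. We may assume $d>0$.

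After shrinking $X$, choose a resolution $Y\to\overline Z$, smooth and projective over $X$. We arrange that it is an isomorphism over a fibrewise dense open $U\subseteq\overline Z$, and that $Y\setminus U$ is a relative strict normal crossings divisor. Let $D$ be the disjoint union of the components of this divisor. With $i=d$, this is a datum for $\overline A$.

We check the hypothesis of Theorem \ref{LVthm}. Write $U_m=[m]^{-1}U_x$. By \cite{De71},
\[ \VV_{m,x}=\Gr^W_dH^d_c(U_m). \]
Let $\widetilde U_m\subseteq[m]^{-1}Z_x$ be the preimage of $U_m$. It is smooth, projective and surjective over $U_m$, so $\VV_{m,x}$ injects into $\Gr^W_dH^d_c(\widetilde U_m)$.

The last group is the image of $H^d_c(\widetilde U_m)$ in the cohomology of a resolution of $[m]^{-1}Z_x$. By the decomposition theorem, this map factors through the canonical map to $IH^d([m]^{-1}Z_x)$. So $\VV_{m,x}$ is a Galois subquotient of the intersection cohomology, and is unramified outside $S$. By Theorem \ref{LVthm}, $V_\eta$ is projectively constant.

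Let $\cP$ be the constituent given by the intersection complex of $\overline Z$. A very general fibre of $\overline Z$ has finite stabilizer, so $V_\eta(\cP)\neq0$ by (C). The restriction of $\cP_x$ to $\overline Z_x\setminus U_x$ lies in perverse degrees at most $-1$. By (A), its twist by a general $\chi$ has no cohomology in degree zero. So $V_\chi(\cP)\subseteq H^d(Y_x,L_\chi)$ restricts to zero on $D_x$, which means that $V_\chi(\cP)\subseteq V_\chi$.

Proposition \ref{rigid} now applies to $\cP$. Taking supports, we see that the general fibres of $\overline Z$ are translates of one another. The same is then true of $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Enlarge $S$ to contain the primes above $\ell$ and the bad primes of $A$. For $v\notin S$, let $\cY$ be a smooth proper $\OO_v$-scheme whose generic fibre is birational to $Z_{K_v}$. The rational map to $A$ extends to a morphism from $\cY$ to the abelian scheme, by Weil's extension theorem and the N\'eron property.

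Its pullback along $[\ell^k]$ is smooth and proper over $\OO_v$, and so has unramified cohomology. The generic fibre of this pullback is a resolution of $[\ell^k]^{-1}Z$. Hence $IH^*([\ell^k]^{-1}Z)$ is a Galois subquotient of that cohomology, and Theorem \ref{main1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Every smooth projective family over $X$ spreads out. So every datum over $X$ defined over $\Qb$ satisfies the hypothesis of Theorem \ref{LVthm}, for a suitable $K$.

Let $\cP$ be a constituent and $x$ a very general point. By (C), $\cP_x$ has a summand $L_\psi\otimes q^*Q[b]$, where $q\colon A\to A/B$, $b=\dim B$, $\psi$ is torsion, and $Q$ has positive Euler characteristic. Define $\cQ$ by
\[ \cQ[\dim X]={}^p\mathcal H^{-b}Rq_*(\cP[\dim X]\otimes L_\psi^{-1}). \]
There are countably many pairs $(B,\psi)$, so we may assume that the formation of $\cQ$ commutes with restriction to $x$. Thus $\cQ_x$ contains $Q$. By \cite[4.2.6]{BBD} and the simplicity of $\cP$, we have $\cP=L_\psi\otimes q^*\cQ[b]$, and $\cQ$ is simple.

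Let $Y'$ be the pullback of $Y$ along multiplication by the order of $\psi$. Map it to $A/B$ by the composite $Y'\to Y\to A\to A/B$. Then $\cQ$ is a constituent for this family, and $V_\eta(\cQ)\neq0$. By Theorem \ref{LVthm}, applied with $D=\emptyset$, and Proposition \ref{rigid}, the sheaf $\cQ$ is a sum of split sheaves on a finite \'etale cover of $X$. On a further such cover the translations lift from $A/B$ to $A$, and then $\cP$ is a sum of split sheaves.
\end{proof}

\section{Albanese fibres of dimension at most one}\label{sec:alb}

\begin{prop}\label{isotrivial}
Let $X$ be smooth, connected and arithmetically dense. Let $f\colon Y\to X$ be a smooth projective family over $\Qb$ of canonically polarized $n$-folds of Albanese dimension at least $n-1$. Then all fibres of $f$ are isomorphic.
\end{prop}

The proof occupies this section. By the Chevalley--Weil theorem, finite \'etale covers of $X$ are arithmetically dense, and we replace $X$ by such covers freely. We use three theorems of Faltings in the following form.

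\begin{lem}\label{faltings}
\begin{enumerate}
\item Every abelian scheme over $X_\C$ becomes constant on a finite \'etale cover.
\item The image of a morphism from $X_\C$ to an abelian variety is dense in a translate of an abelian subvariety.
\item Let $s\colon X\to B$ be a dominant morphism to an abelian variety, and let $G\subseteq B$ be an open set containing $s(X)$, all over $\Qb$. Then $B\setminus G$ has codimension at least two.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) failed, a cover of $X_\C$ would have a nonconstant map to a fine moduli space of polarized abelian varieties. By specialization there would be such a map over $\Qb$, contradicting \cite{Fa83}.

The map in (2) factors through the Albanese variety of a compactification of $X$. Up to translation it is therefore defined over $\Qb$, and \cite{Fa94} applies.

For (3), a nonzero effective divisor on $B$ is the pullback of an ample divisor on a nonzero quotient of $B$. The complement of an ample divisor has finitely many integral points \cite{Fa91}.
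\end{proof}

\subsection{Descent of the Hodge structures}
By Lemma \ref{faltings}(1), we may assume that the relative Albanese variety is $A\times X$. A closed point of the generic fibre gives a map from that fibre to $A$, equal to a multiple of an Albanese map. By Weil's extension theorem it extends to $a\colon Y\to A$.

The image of $(a,f)$ is the support of a constituent. By Theorem \ref{structure}, after subtracting a section from $a$, this image is $Z\times X$. The general fibres of $Y_x\to Z$ are finite, or are disjoint unions of curves of genus $g\geq2$. In the finite case, all statements below about curves and Jacobians should be ignored.

Let $\cU$ be the largest open subset of $Z^{\rm sm}\times X$ over which $Y$ is smooth. By generic smoothness on each $Y_x$, it meets every $Z\times\{x\}$. Let $R^0$ and $R^1$ be the integral cohomology of $Y$ over $\cU$. By Theorem \ref{structure}, on a dense open subset we have
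\begin{equation}\label{dec}
R^j\otimes\C=\bigoplus_{k\in I_j}\tau_{s_k}(L_k\boxtimes W_k)\qquad(j=0,1).
\end{equation}
We normalize so that all $s_k$ vanish at a fixed point of $X(\Qb)$. Then $s_k$ takes values in the identity component $A_0$ of the stabilizer of $Z$. The $L_k$ are local systems on a smooth dense open $U\subseteq Z$, and they underlie polarizable complex variations of Hodge structure.

\begin{lem}
Each $W_k$ has finite monodromy.
\end{lem}

\begin{proof}
For $k\in I_0$ this holds because $R^0$ has finite monodromy. For $k\in I_1$, consider the largest sub-local system of $\tau_{-s_k}R^1_\Q$ which extends to $U\times X$. It is a sum of isotypic components, and so is a subvariation of Hodge structure. By Griffiths's extension theorem, it comes from an abelian scheme over $U\times X$. Its complexification contains $L_k\boxtimes W_k$. Restrict to $\{z\}\times X$ and apply Lemma \ref{faltings}(1).
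\end{proof}

So we may assume that every $W_k$ is trivial. By Lemma \ref{faltings}(2), the map $(s_k)_k$ has dense image in an abelian subvariety of a power of $A_0$. Replacing this subvariety by an \'etale cover, we obtain a dominant morphism $s\colon X\to B$ over $\Qb$ which is surjective on fundamental groups. There are homomorphisms $b\mapsto b_k$ from $B$ to $A_0$ with $s_k=s(\cdot)_k$. Put
\[ \cU_B=\{(z,b)\in Z\times B: z-b_k\in U\text{ for all }k\}. \]

\begin{lem}\label{descent}
There are a finite \'etale cover $\cU'\to\cU_B$ and a principally polarized abelian scheme $J$ over $\cU'$ which pull back, generically on $Z\times X$, to the Stein factorization and relative Jacobian of $Y$.
\end{lem}

\begin{proof}
The map $\cU_B\to B$ is smooth and surjective with connected fibres. So the kernel of $\pi_1(\cU_B)\to\pi_1(B)$ comes from a general fibre \cite[Lemma 1.5]{Nori}. It follows that $\beta=\mathrm{id}\times s$, restricted to any dense open subset of $\beta^{-1}\cU_B$, is surjective on fundamental groups. By \eqref{dec}, the monodromy of $R^j$ factors through $\pi_1(\cU_B)$. Hence the lattices, cup products and polarizations descend.

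By \cite[Proposition 1.13]{De87}, we have $R^1\otimes\C=\bigoplus\beta^*N_\alpha\otimes H_\alpha$ as complex variations of Hodge structure. Here the $N_\alpha$ are irreducible variations on $\cU_B$, and the $H_\alpha$ are constant. So the Hodge decomposition descends too. It is compatible with the real structure and the polarization on the dense image of $\beta$, and therefore everywhere.

The descended algebra $R^0$ defines $\cU'$, and the descended module $R^1$ defines $J$.
\end{proof}

\subsection{Descent of the family}
We recall the Torelli theorem over a field of characteristic zero \cite{Se}. A principally polarized abelian variety which is geometrically a Jacobian is the twist of the Jacobian of a curve $C$ by a quadratic character $\varepsilon$. We take $\varepsilon=1$ if $C$ is hyperelliptic, and then the pair $(C,\varepsilon)$ is unique.

We also use the following observation.

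\smallskip
\noindent$(*)$ \emph{Let $\cY$ be smooth and projective over a discrete valuation ring $R\supseteq\C$, and fix an $R$-point of $B$. Suppose the generic fibre surjects onto $Z$, with Stein factorization and Jacobian given generically by $(\cU',J)$. Then the same is true of the special fibre.}
\smallskip

Indeed, the map to $Z$ extends to $\cY$ by Weil's theorem. On the special fibre it is surjective by properness, and generically smooth. So $\cY$ is smooth over the local ring of $Z_R$ at the generic point of the special fibre. Over this discrete valuation ring, \'etale covers and polarized abelian schemes are determined by their generic fibres.

Let $M$ be the coarse moduli space of canonically polarized manifolds with the given Hilbert polynomial \cite{Vi}, and let $\mu\colon X\to M$ be the moduli map. The moduli stack is proper over $M$. So a family over the fraction field of $R$ whose moduli point extends to $R$ acquires a smooth canonically polarized model after a finite extension.

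\begin{lem}\label{graph}
Let $G\subseteq B\times M$ be the closure of $(s,\mu)(X)$. Then $G\to B$ is an open immersion, and its complement has codimension at least two. For $b\in G$, the fibre of $J$ at a general point of $\cU'$ above $b$ is the Jacobian of a smooth curve.
\end{lem}

\begin{proof}
A point $(b,[Y'])$ of $G$ is a limit along a curve in $X$. By $(*)$, the variety $Y'$ maps onto $Z$, with Stein factorization and Jacobian given by the fibre of $(\cU',J)$ at $b$. This proves the last assertion.

By the Torelli theorem, $b$ determines the function field of $Y'$. As $Y'$ is canonically polarized, $b$ determines $Y'$. So $G\to B$ is injective and dominant, and it is an open immersion by Zariski's main theorem. Now apply Lemma \ref{faltings}(3).
\end{proof}

Apply the Torelli theorem to $J$ over $\C(\cU')$, obtaining $(C,\varepsilon)$. In the finite case put $\varepsilon=1$. By uniqueness, $\varepsilon$ becomes trivial after base change from $B$ to $X$, and $C$ becomes the generic fibre of $Y$ over its Stein factorization. The generic fibre of $\cU'\to B$ is geometrically irreducible. So $\varepsilon$ comes from a quadratic character of $\C(B)$ which is trivial over $\C(X)$.

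Regard the function field of $C$, or of $\cU'$ in the finite case, as a function field over $\C(B)$. Let $\mathbf Y$ be its canonical model. The base change of $\mathbf Y$ to $\C(X)$ is the generic fibre of $f$. In particular, $\mathbf Y$ is smooth and canonically polarized.

\begin{lem}\label{inertia}
Let $\Delta\subset B$ be a prime divisor. If $\varepsilon$ is unramified along $\Delta$, then $\mathbf Y$ has a smooth canonically polarized model at the generic point of $\Delta$. If $\varepsilon$ is ramified, then $C$ specializes above $\Delta$, after a ramified base change, to a smooth hyperelliptic curve.
\end{lem}

\begin{proof}
By Lemma \ref{graph}, there is such a model after a finite Galois extension of the completed local ring. The inertia group acts on its special fibre over $Z$. By $(*)$, it acts trivially on the Stein factorization, and through $\varepsilon$ on the Jacobian.

If $\varepsilon$ is unramified, the action on the special fibre is therefore trivial, and the model descends. Otherwise the special curve has an automorphism acting as $-1$ on its Jacobian, and so is hyperelliptic.
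\end{proof}

\subsection{The Ceresa cycle}

\begin{prop}\label{eps}
The character $\varepsilon$ is unramified along every prime divisor of $B$.
\end{prop}

Suppose not. Then $C$ is not hyperelliptic, and $g\geq3$. Call the prime divisors along which $\varepsilon$ ramifies \emph{branch divisors}.

For a family of smooth curves of genus $g\geq3$ with first homology $H$, the Ceresa cycle defines an admissible normal function $\nu$ for the variation $\bigwedge^3H/H$. Its class $\kappa$, in $H^1$ of the base with coefficients in $\bigwedge^3H_\Q/H_\Q$, is pulled back from the mapping class group \cite{Hain}. We need three facts.
\begin{enumerate}
\item[(N1)] The class $\kappa$ vanishes on a small punctured disk around any puncture of an algebraic curve mapping to the base \cite{BFNP}.
\item[(N2)] If $\kappa=0$, then $\nu$ is locally constant as a section of a flat bundle of real tori. This follows from the theorem of the fixed part \cite{SZ}.
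\item[(N3)] On Teichm\"uller space, $\nu$ is locally constant along the hyperelliptic locus, and its differential is injective on the normal directions \cite{Harris}. So, near a hyperelliptic point, the level set of $\nu$ is the hyperelliptic locus.
\end{enumerate}

Spread out $C$ and push its class forward along $\cU'\to\cU_B$. We get a class $\kappa\in H^1(\cU^\circ,\varepsilon\otimes\MM)$ on a dense open $\cU^\circ\subseteq\cU_B$. Here $\MM$ is a polarizable variation of Hodge structure on $\cU_B$, with a lattice. As a local system it is a summand of the third tensor power of the descended $R^1$. So $\MM_\C$ is a summand of a direct sum of local systems
\begin{equation}\label{triple}
\mathbb L=L_j(z-b_j)\otimes L_k(z-b_k)\otimes L_l(z-b_l).
\end{equation}

\begin{lem}\label{nonzero}
The restriction of $\kappa$ to a general fibre of $\cU^\circ\to B$ is nonzero.
\end{lem}

\begin{proof}
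Suppose it is zero. Then $\kappa$ is inflated from a class on a dense open subset of $B$, with coefficients in $\varepsilon\otimes\MM_0$. Here $\MM_0$ is the summand of $\MM$ fixed by the fundamental group of a general fibre. It is a polarizable integral variation on $B$, and $\pi_1(B)$ is abelian. So it becomes trivial on a finite \'etale cover $B_1$.

Let $B_2$ be a smooth projective model of the double cover of $B_1$ defined by $\varepsilon$. By (N1), our class extends to $H^1(B_2,\Q)\otimes\MM_0$. It is anti-invariant under the covering involution.

A finite \'etale cover of $X$ dominates $B_2$. By Lemma \ref{faltings}(2), the Albanese map of $B_2$ is surjective. Hence $H^1(B_2,\Q)=H^1(B_1,\Q)$, and there are no anti-invariant classes. Thus $\kappa=0$.

By (N2), $\nu$ is locally constant. By Lemma \ref{inertia}, our family of non-hyperelliptic curves specializes to a smooth hyperelliptic curve. This contradicts (N3).
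\end{proof}

\begin{lem}\label{crossing}
Suppose $b_0\in G$ lies on a branch divisor. Then it lies on only one, and that divisor is a translate of an abelian subvariety.
\end{lem}

\begin{proof}
Assume the conclusion fails. We show that the component of $\kappa$ in each $\varepsilon\otimes\mathbb L$ vanishes on a general fibre, contradicting Lemma \ref{nonzero}.

By (N1), this component extends to the open set where $z-b_j$, $z-b_k$, $z-b_l$ lie in $U$ and $b$ is off the branch divisors. Regard it there as a local system $\mathcal E$ of affine spaces under $\varepsilon\otimes\mathbb L$. We want a flat section of $\mathcal E$ on a general fibre.

\emph{Slicing.} Replace $Z$ by its normalization, on which $A_0$ still acts. Let $E$ be a general complete intersection curve in $Z$, or $Z$ itself if $Z$ is a curve. By the Lefschetz theorem for fundamental groups, it is enough to find a flat section over the part of $E$ lying in a general fibre.

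For $b=b_0$, the curve $E$ meets the translates by $b_j,b_k,b_l$ of the divisorial components of $Z\setminus U$ transversally, at general points of these divisors. Choose small disjoint disks around the intersection points. Let $\Omega$ be a small ball around $b_0$, and let $\Omega^\circ$ be the complement of the branch divisors in $\Omega$. For $b\in\Omega$, the translated divisors meet each disk in \emph{at most three} points, one for each factor in \eqref{triple}. These points depend holomorphically on $b$.

\emph{Outside the disks.} Let $z\in E$ be general. By Lemma \ref{graph}, the fibres of $J$ above $(z,b_0)$ are Jacobians of smooth curves. So the map to the coarse moduli space of curves extends to these points, and the local monodromy in the mapping class group is finite. Thus $\pi_1(\Omega^\circ)$ acts on the fibre of $\mathcal E$ at $z$ through a finite group. The linear part of the action is the nontrivial character $\varepsilon$, so there is a unique fixed point $\sigma$.

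Loops in $E$ outside the disks commute with $\pi_1(\Omega^\circ)$, and hence fix $\sigma$. So $\sigma$ is a flat section of $\mathcal E$ over the product of $\Omega^\circ$ with the complement of the disks.

\emph{Inside a disk.} Let $\Delta$ be a branch divisor through $b_0$, and let $b\in\Delta\cap\Omega$ be general. Consider a loop in the disk, based on its boundary, which avoids the marked points at $b$. For nearby parameters, this loop commutes with a meridian of $\Delta$. The meridian has linear part $-1$ and unique fixed point $\sigma$. So the loop fixes $\sigma$.

Say that two marked points \emph{collide along $\Delta$} if they coincide on $\Delta$ but not identically. If there is a $\Delta$ through $b_0$ along which no two points of the disk collide, the loops just considered generate the fundamental group of the punctured disk. Then $\sigma$ extends over the punctured disk.

Suppose two points collide along $\Delta$, say those with indices $j$ and $k$. As $E$ is general, the two translated divisors themselves coincide along $\Delta$. Let $D_0$ be their common value at $b_0$. Then $\Delta$ is a component of a coset of the proper subgroup
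\[ \{b: b_j-b_k\text{ stabilizes }D_0\}, \]
and so is a translate of an abelian subvariety.

Moreover, moving transversally to $\Delta$ translates one divisor relative to the other by a vector field that does not preserve $D_0$. This field is transversal to $D_0$ at a general point. So the difference of the two marked points is a local equation of $\Delta$.

It remains to treat a disk with a collision along every branch divisor through $b_0$. By our assumption there are then at least two of these divisors, $\Delta_1$ and $\Delta_2$. They are distinct translates of abelian subvarieties, and so are transversal. The colliding pairs are therefore different. We can label the three points $c_1,c_2,c_3$ so that $c_1-c_2$ and $c_2-c_3$ are local equations of $\Delta_1$ and $\Delta_2$. These two functions are part of a coordinate system at $b_0$.

Take a configuration close to one in which the points lie on a line in the order $c_1,c_2,c_3$, and let $\gamma_1,\gamma_2,\gamma_3$ be the standard loops. Moving to $\Delta_1$ through such configurations shows that $\gamma_3$ and $\gamma_1\gamma_2$ fix $\sigma$. Moving to $\Delta_2$ shows that $\gamma_1$ fixes $\sigma$. These three loops generate, so $\sigma$ extends over this punctured disk too.
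\end{proof}

\begin{proof}[Proof of Proposition \ref{eps}]
Let $\Delta$ be a branch divisor. It meets $G$, so by Lemma \ref{crossing} it is a fibre $q^{-1}(y)$ of a quotient map $q\colon B\to E_0$ onto an elliptic curve. By the same lemma, no other branch divisor meets $\Delta$ inside $G\supseteq s(X)$.

The character $\varepsilon$ is defined by the square root of a rational function on $B$, and this function becomes a square on $X$. Hence the divisor $(q\circ s)^*(y)$ is divisible by $2$.

Choose a Galois cover $E_1\to E_0$ ramified only over $y$, with ramification index $2$. For instance, map $\pi_1(E_0\setminus\{y\})$ onto the quaternion group. Then $E_1$ has genus at least two. By Abhyankar's lemma and purity, the normalization of $X\times_{E_0}E_1$ is finite \'etale over $X$. Its components dominate $E_1$, which contradicts Lemma \ref{faltings}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{isotrivial}]
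By Proposition \ref{eps} and Lemma \ref{inertia}, $\mathbf Y$ spreads out to a smooth family of canonically polarized varieties over an open subset of $B$ whose complement has codimension at least two. This open subset has logarithmic Kodaira dimension zero, and so is special in the sense of Campana. By Taji's theorem \cite{Taji}, a smooth canonically polarized family over a special base is isotrivial. Hence $\mu$ is constant.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec:final}

We first show that the integral models in question lie in a single Hilbert scheme.

\begin{lem}\label{bounded}
Given $h$, there are an integer $N\geq1$ and a finite set of rational primes with the following property. If $v$ lies above none of these primes, and $\cY$ is smooth and projective over $\OO_v$ with ample canonical bundle and Hilbert polynomial $h$, then $\omega_{\cY}^{N}$ is relatively very ample.
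\end{lem}

\begin{proof}
By Matsusaka's theorem, the possible geometric generic fibres occur in one family over a $\Q$-scheme of finite type. By Noetherian induction, it suffices to treat those occurring over a dense open subset of an integral base.

After an alteration and compactification of the base, there is a weakly semistable model $\widetilde\cW\to\overline T$ of the family \cite{AK}. Its relative canonical model $\cW\to\overline T$ is flat with reduced fibres \cite{BCHM,Karu}. Choose $N$ so that $\mathcal L=\omega^{[N]}_{\cW/\overline T}$ is a relatively very ample line bundle, whose positive powers have no higher direct images and whose section ring is generated in degree one. The sections of $\mathcal L$ are relative logarithmic pluricanonical forms on $\widetilde\cW$. Spread all of this out, inverting finitely many primes.

After a finite extension $R$ of $\OO_v$, there is an $R$-point of $\overline T$ such that $\cW_R$ and $\cY_R$ have the same generic fibre. Both schemes are normal.

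The local ring of $\cY_R$ at the generic point of its special fibre maps to $\widetilde\cW$, by properness. In this ring, every nonzero element is a unit times a power of a uniformizer of $R$. So relative logarithmic forms pull back to regular forms, and
\[ H^0(\cW_R,\mathcal L)\subseteq H^0(\cY_R,\omega^N). \]

Conversely, $\cW_R$ is smooth over $R$ at the generic points of its special fibre, and its local rings there map to $\cY_R$. Hence
\[ H^0(\cY_R,\omega^{Nk})\subseteq H^0(\cW_R,\mathcal L^k)\quad\text{for all }k. \]
The two section rings therefore agree, and $(\cY_R,\omega^N)\cong(\cW_R,\mathcal L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Enlarge $S$ so that Lemma \ref{bounded} applies and $\OO_{K,S}$ is a principal ideal domain. Each variety in the theorem then gives an $\OO_{K,S}$-point of a fixed Hilbert scheme of smooth subschemes of projective space with ample canonical bundle.

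Let $X$ be a resolution of an irreducible component of the Zariski closure of these points. It is arithmetically dense. The Albanese dimension of a smooth projective variety is the largest $d$ for which $\bigwedge^{2d}H^1\to H^{2d}$ is nonzero, so it is constant in the family over $X$. By Proposition \ref{isotrivial}, all fibres of this family are isomorphic. Thus there are finitely many isomorphism classes over $\overline K$.

Fix a model $\cY$ in one class, and enlarge $S$ so that $\Aut(\cY)$ is finite \'etale over $\OO_{K,S}$. Let $\cY'$ be another model in the same class. By Matsusaka and Mumford \cite{MM}, every isomorphism of generic fibres, over any finite extension of $K$, extends to the models. So $\operatorname{Isom}(\cY,\cY')$ is a torsor under $\Aut(\cY)$, and it determines $\cY'$. By Hermite's theorem, there are finitely many such torsors.
\end{proof}

\end{document}
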